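\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\hel}{d_{\mathrm{H}}^2}
\newcommand{\kl}{d_{\mathrm{KL}}^2}
\newcommand{\dx}{d_X^2}
\newcommand{\uphi}{\underline{\phi}}

\begin{document}

\title{The risk of the multivariate log-concave maximum likelihood estimator at every density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To each log-concave density $f$ on $\R^d$ and each sample size $n$ we attach an explicit, affine invariant quantity $R_n(f)$. It is computed from the volumes of the regions on which $\log f$ is nearly affine. We prove that the risk of the log-concave maximum likelihood estimator at $f$, in log-likelihood ratio loss, lies between two multiples of $R_n(f)$. The constants depend only on $d$, apart from a factor $\log^2 n$ when $d=4$. For $d\le3$ the Hellinger and Kullback--Leibler risks also have order $R_n(f)$, and the estimator is locally minimax around every log-concave density. One consequence is a sharp oracle inequality in all dimensions for densities that are close to log-affine on $k$ simplices. Its rate is $(k/n)\log^d(en/k)$ for $d\le3$, where the power of the logarithm is optimal, and $(k/n)^{4/d}$ for $d\ge5$. We also show that for $d\ge5$ the estimator is suboptimal over smooth, strongly log-concave densities: its worst-case squared Hellinger risk there has order $n^{-2/d}$.
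\end{abstract}

\section{Introduction}

Shape-constrained maximum likelihood estimators have no tuning parameters, yet their accuracy depends strongly on the function being estimated. This phenomenon, called adaptation, is usually studied by choosing a subclass of simple functions and proving an improved upper bound on it. The underlying question is to find the risk at each function in the model. This paper addresses that question for log-concave density estimation.

Let $\F_d$ be the set of upper semi-continuous, log-concave densities on $\R^d$. Let $X_1,\ldots,X_n$, with $n\ge d+1$, be independent with density $f\in\F_d$. Almost surely the likelihood has a unique maximiser $\hat f_n$ over $\F_d$. It is supported on the convex hull of the data, and its logarithm is piecewise affine there \citep{CSS2010}. We use the losses $\hel(f,g):=\int(f^{1/2}-g^{1/2})^2$, $\kl(f,g):=\int f\log(f/g)$ and
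\[
\dx(\hat f_n,f):=\frac1n\sum_{i=1}^n\log\frac{\hat f_n(X_i)}{f(X_i)}.
\]
As \citet{KGS2018} observed, Remark~2.3 of \citet{DSS2011} gives
\begin{equation}\label{losses}
\hel(\hat f_n,f)\le\kl(\hat f_n,f)\le\dx(\hat f_n,f).
\end{equation}

The worst-case squared Hellinger risk has order $n^{-4/5}$ for $d=1$ and, up to a logarithmic factor, $n^{-2/(d+1)}$ for $d\ge2$ \citep{KS2016,KDR2019}. \citet{KGS2018} proved that for $d=1$ the $\dx$ risk is $O(kn^{-1}\log^{5/4}n)$ if $\log f$ is close to a concave function with $k$ affine pieces. \citet{FGKS2021} obtained analogues for $d=2,3$, with logarithmic exponents $9/2$ and $8$, as well as improved rates for smooth densities when $d=3$. For $d\ge4$, \citet{KG2025} obtained the squared Hellinger rate $c(k)n^{-4/d}$ when $\log f$ is a minimum of $k$ affine functions. In multivariate convex regression, \citet{KGGS2024} found the adaptive rate $(k/n)^{4/d}$ for $d\ge5$, up to logarithmic factors, and showed that least squares is suboptimal in those dimensions.

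Each of these results rests on approximation by a particular subclass. In Section~\ref{sec:main} we give a single formula that bounds the risk from above and below at every $f\in\F_d$. Rates for subclasses then follow from deterministic calculations. Section~\ref{sec:poly} carries these out for piecewise log-affine densities and Section~\ref{sec:smooth} for smooth densities.

Our formula is closest in spirit to the theorem of \citet{BL1988}. They showed that, in every convex body, the expected volume missed by the convex hull of $n$ uniform points is comparable to the volume of the `wet part'. Like them we use the regions of \citet{Macbeath1952}. Coverings by Macbeath ellipsoids appear in \citet{AM2018}, and cap coverings for log-concave measures in \citet{Pafis2026}. Stochastic convex geometry is also the basis of the proof of \citet{KG2025}. The idea of a separate benchmark for each convex function is developed by \citet{CL2015}, for univariate estimation at a point. For least squares over a convex set, \citet{Chatterjee2014} expresses the risk at each signal through localised Gaussian widths. That result does not apply here, and it leaves the widths to be evaluated.

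The proofs are in Section~\ref{sec:proofs}, with auxiliary results in the Appendix. We write $B$ for the closed Euclidean unit ball of $\R^d$, $|A|$ for the volume of a set $A$, and $\log_+:=\max(\log,0)$. The positive constants $c,C$, and those implicit in $\lesssim$, $\gtrsim$ and $\asymp$, depend only on $d$ and on any quantities shown as subscripts. For the density $f$ under discussion, $P$ is its distribution, $\phi:=\log f$, and $D=D_f$ is the interior of $\{f>0\}$. We call $f$ isotropic if it has mean zero and identity covariance. In that case
\begin{equation}\label{iso}
f(x)\le Ce^{-c\|x\|}\ \text{ on }\R^d,\qquad f\ge c\ \text{ on }cB;
\end{equation}
see, e.g., \citet[Section~3.1]{Samworth2025}.

\section{Rates for an arbitrary log-concave density}\label{sec:main}

For $x\in D$ and $t\in(0,1]$, define the symmetric convex body
\[
M(x,t):=\bigl\{z\in\R^d:\ \phi(x+z)+\phi(x-z)\ge2\phi(x)-t,\ \ \min\{\phi(x+z),\phi(x-z)\}\ge\phi(x)-1\bigr\}.
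\]
On $x+M(x,t)$, the function $\phi$ is within $t$ of an affine function and $f$ is constant up to a factor $e$. The expected number of observations in this region is therefore comparable to
\[
N(x,t):=nf(x)|M(x,t)|.
\]
Let
\[
\alpha:=\min(1/2,\,2/d),\qquad r(N):=\min(1,N^{-\alpha}).
\]
One should think of $r(N)$ as the amount by which $N$ observations can move a concave fit. Let $\tau(x)$ be the unique $t\in(0,1]$ satisfying the balance equation $t=r(N(x,t))$, and put
\[
R_n(f):=\int_D\tau(x)^2f(x)\,dx .
\]
This quantity is defined for all real $n>0$. It is affine invariant, non-increasing in $n$ and at most $1$. Let $\Lambda_n:=\log^2n$ if $d=4$ and $\Lambda_n:=1$ otherwise.

\begin{theorem}\label{main}
Let $d\ge1$, $n\ge d+1$ and $f\in\F_d$. Then
\begin{equation}\label{main.eq}
R_n(f)\lesssim\E_f\,\dx(\hat f_n,f)\lesssim\Lambda_nR_n(f).
\end{equation}
If $d\le3$, then also $\E_f\,\hel(\hat f_n,f)\asymp\E_f\,\kl(\hat f_n,f)\asymp R_n(f)$.
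\end{theorem}

Nothing is assumed about the support, tails or smoothness of $f$, and $f$ may vary with $n$. As a first illustration, let $f$ be uniform on $B$ with $d\ge2$. Then $|M(x,t)|\asymp(1-\|x\|)^{(d+1)/2}$ for all $t$, so $R_n(f)\asymp n^{-2/(d+1)}$.

In low dimensions $R_n(f)$ also measures the difficulty of the estimation problem itself. Let $\F(f,n):=\{g\in\F_d:\hel(g,f)\le R_n(f)\}$.

\begin{theorem}\label{local}
Let $d\le4$, $n\ge d+1$ and $f\in\F_d$. With the infimum taken over all estimators,
\[
R_n(f)\lesssim\inf_{\tilde f_n}\sup_{g\in\F(f,n)}\E_g\,\hel(\tilde f_n,g)\le\sup_{g\in\F(f,n)}\E_g\,\hel(\hat f_n,g)\lesssim\Lambda_nR_n(f).
\]
\end{theorem}

Thus for $d\le3$, a statistician who is told that the truth lies in $\F(f,n)$ can improve on the maximal risk of $\hat f_n$ there by at most a constant factor, whatever $f$ is.

Our lower bounds on the Hellinger risk of $\hat f_n$ come from the following criterion. For $\theta\in(0,1]$, let $\tau_\theta(x)$ solve $t=\theta r(N(x,t))$, and put $R_{n,\theta}(f):=\theta^{-2}\int\tau_\theta^2f$. Then $\tau_\theta\le\tau\le\tau_\theta/\theta$, so $R_{n,\theta}(f)\ge R_n(f)$.

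\begin{proposition}\label{crit}
Let $d\ne4$ and $n\ge d+1$. There is $c_0=c_0(d)>0$ such that, if $f\in\F_d$ and $\theta R_{n,\theta}(f)\le c_0R_n(f)$, then $\E_f\,\hel(\hat f_n,f)\gtrsim_\theta R_n(f)$.
\end{proposition}

Two questions are left open. We do not close the logarithmic gap at $d=4$. For $d\ge4$ we do not determine the Hellinger risk at every density: it is always $O(\Lambda_nR_n(f))$, but we prove a matching lower bound only under the hypothesis of Proposition~\ref{crit}.

The proof of Theorem~\ref{main} covers $D$ by ellipsoids comparable to $x+M(x,\tau(x))$ and treats the likelihood one ellipsoid at a time. Two geometric results allow the local estimates to be combined without logarithmic loss. For the upper bound, Proposition~\ref{maximal} controls the local suprema of the ratio of two log-concave functions by their Hellinger distance. For the lower bound, Proposition~\ref{barrier} constructs a concave function at distance about $\tau(x)$ below $\phi$ that is strongly concave on each ellipsoid. This leaves room for independent perturbations even where $\phi$ is flat or has a kink.

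\section{Rates for densities that are close to piecewise log-affine}\label{sec:poly}

Let $\G_k$ be the set of mixtures $\sum_{i=1}^kp_ig_i$, where each $g_i$ is a density supported on a $d$-simplex and log-affine there, and the simplices have disjoint interiors. Members of $\G_k$ need not be log-concave.

\begin{theorem}\label{oracle}
Let $n\ge d+1$.

(i) For every $f\in\F_d$,
\[
\E_f\,\dx(\hat f_n,f)\le\min_{1\le k\le n}\Bigl\{C\rho_{n,k}+\inf_{g\in\G_k}\hel(f,g)\Bigr\},\qquad
\rho_{n,k}:=\begin{cases}(k/n)\log^d(en/k)&\text{if }d\le3,\\ (k/n)\log^Cn&\text{if }d=4,\\ (k/n)^{4/d}&\text{if }d\ge5.\end{cases}
\]

(ii) If $d\le3$ and $f$ is uniform on a simplex, then $\E_f\,\hel(\hat f_n,f)\gtrsim n^{-1}\log^dn$. If $d\ge5$ and $f\in\F_d$ agrees almost everywhere with a member of $\G_k$, then $\E_f\,\hel(\hat f_n,f)\gtrsim_kn^{-4/d}$.
\end{theorem}

For $d\le3$, a polytope with $m$ facets can be cut into $O(m)$ simplices. So a piecewise log-affine density whose polyhedral pieces have $\Gamma$ facets in total is a Hellinger limit of members of $\G_k$ with $k\lesssim\Gamma$. Theorem~\ref{oracle} therefore implies the oracle inequalities for such densities in \citet{KGS2018} and \citet{FGKS2021}. It adds the following.
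\begin{enumerate}
\item The logarithmic exponents $5/4$, $9/2$ and $8$ become $1$, $2$ and $3$, which cannot be lowered.
\item For all $k$, the approximation error is a squared Hellinger distance rather than a Kullback--Leibler divergence, still with leading constant $1$. The support of $g$ need not contain that of $f$. \citet{FGKS2021} suspected that this condition was unnecessary.
\item For $d\ge5$, where the exponent $4/d$ is due to \citet{KG2025}, the bound is an oracle inequality for the larger loss $\dx$, with explicit dependence on $k$. The exponent is attained at every log-concave member of $\G_k$.
\end{enumerate}

\section{Rates for smooth densities}\label{sec:smooth}

\citet{SW2010} predicted the rate $n^{-4/(d+4)}$ for $\hat f_n$, by analogy with the estimation of twice differentiable densities. Over all of $\F_d$ this fails for $d\ge3$ because of boundary effects \citep{KS2016}. It is natural to ask whether smoothness restores it. For $\kappa\ge1$, let $\mathcal S_\kappa$ be the set of densities $e^\phi$ with $\phi\in C^2(\R^d)$, $\nabla\phi(0)=0$ and $I\preceq-\nabla^2\phi\preceq\kappa I$.

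\begin{theorem}\label{smooth}
Let $n\ge d+1$ and $\gamma:=\min\{4/(d+4),\,2/d\}$.

(i) For every $f\in\mathcal S_\kappa$, we have $n^{-\gamma}\lesssim_\kappa\E_f\,\dx(\hat f_n,f)\lesssim_\kappa\Lambda_nn^{-\gamma}$.

(ii) If $d\ge5$, there is $\kappa=\kappa(d)$ such that $\sup_{f\in\mathcal S_\kappa}\E_f\,\hel(\hat f_n,f)\asymp n^{-2/d}$.

(iii) If $d=3$ and $f\in\F_3$ is isotropic and $L$-Lipschitz, then $\E_f\,\dx(\hat f_n,f)\lesssim_Ln^{-4/7}$.
\end{theorem}

The Hellinger $\epsilon$-entropy of $\mathcal S_\kappa$ is $O(\epsilon^{-d/2})$, as one sees by approximating $\phi$ to accuracy $\epsilon e^{\|i\|^2/8}$ on the unit cube at $i\in\mathbb Z^d$. Its minimax risk is therefore $O(n^{-4/(d+4)})$ \citep{Birge1983}. So over these classes the predicted rate holds for $d\le3$, holds up to $\log^2n$ for $d=4$, and fails for $d\ge5$, where maximum likelihood is suboptimal. The example behind (ii) is a smooth counterpart of the piecewise affine regression example of \citet{KGGS2024}.

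Part (iii) applies in particular to $\beta$-H\"older densities with $\beta\in(1,3]$. For these, \citet{FGKS2021} obtained the exponent $\min\{(\beta+3)/(\beta+7),4/7\}$, up to logarithmic factors.

\section{Proofs of main results}\label{sec:proofs}

\subsection{Cells, and two geometric propositions}

By Lemma~\ref{geom}(ii), $t\mapsto N(x,t)$ is continuous and non-decreasing. Hence $\tau_\theta$ is well defined, and
\begin{equation}\label{between}
\tau_\theta(x)\text{ lies between }t\text{ and }\theta r(N(x,t))\text{ for every }t\in(0,1].
\end{equation}
We often use that $r(sN)\le s^{-1/2}r(N)$ for $s\le1$. Put $u(x):=f(x)|M(x,1)|$. Then $u\le e$ and $\tau\ge r(nu)$, so $R_n(f)\gtrsim n^{-2\alpha}\ge1/n$ for $n\ge1$.

Fix $f$, a real $n>0$ and $\theta\in(0,1]$. Lemma~\ref{cover} provides countably many invertible affine maps $T_jz=x_j+A_jz$ with properties (C1)--(C3) below. Here
\[
E_j:=T_j(B),\quad E_j^*:=T_j(4B),\quad t_j:=\tau_\theta(x_j),\quad N_j:=nP(E_j^*),\quad r_j:=r(N_j),
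\]
and $\ell_j\ge\phi$ is an affine function with $\ell_j(x_j)=\phi(x_j)$.
\begin{itemize}
\item[(C1)] The $E_j$ cover $D$. The $E_j^*$ lie in $D$, and no point belongs to more than $C$ of them. The sets $T_j(cB)$ are disjoint.
\item[(C2)] On $E_j^*$ we have $0\le\ell_j-\phi\le t_j$ and $|\ell_j-\phi(x_j)|\le1$. In particular $f\asymp f(x_j)$ there.
\item[(C3)] For $x\in E_j^*$ we have $\tau_\theta(x)\asymp t_j\asymp\theta r_j$ and $cA_jB\subseteq M(x,t_j)\subseteq CA_jB$.
\end{itemize}
We call the $E_j$ the \emph{cells} for $(f,n,\theta)$. These properties give
\begin{equation}\label{sum}
\sum_jN_jr_j^2\asymp nR_{n,\theta}(f).
\end{equation}
The cells for $(f,1/e,1)$ all have $t_j=1$, and we call them \emph{unit cells}.

For a concave $\chi:\R^d\to[-\infty,\infty)$ with $\int e^\chi<\infty$, put $\psi:=\chi-\phi$ on $D$ and
\[
H^2=H(\chi)^2:=\int(e^{\chi/2}-f^{1/2})^2,\qquad a_j^2:=\frac1{P(E_j^*)}\int_{E_j^*}(e^{\psi/2}-1)^2dP,\qquad s_j:=\sup_{E_j}\psi_+ .
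\]
By (C1), $\sum_jN_ja_j^2\lesssim nH^2$. Let $\mathcal C$ be the class of concave, $1$-Lipschitz functions from $B$ to $[-1,1]$. By Lemma~\ref{reg}, there are constants $a_*\in(0,1)$ and $C_0$ such that $a_j\le a_*$ implies
\begin{equation}\label{good}
|\chi-\ell_j|\lesssim a_j+t_j\ \text{on }T_j(2B),\qquad s_j\le C_0,\qquad \psi\circ T_j|_B\in C(a_j+t_j)(\mathcal C-\mathcal C).
\end{equation}

\begin{proposition}\label{maximal}
There is $h_0=h_0(d)\in(0,1)$ such that, if $H(\chi)\le h_0$ and $\eta\in(0,1]$, then
\[
\sum_{j:\,a_j>\eta}N_je^{s_j/2}\lesssim\eta^{-2}nH^2 .
\]
\end{proposition}

\begin{proposition}\label{barrier}
Let $\theta=1$. There is a concave $\uphi:D\to\R$ such that $\sigma:=\phi-\uphi$ satisfies
\[
0\le\sigma\lesssim\tau+\log_+\frac1{nu}.
\]
Moreover, there is $t_*=t_*(d)\in(0,1)$ such that, whenever $t_j\le t_*$, we have $\sigma\asymp t_j$ on $E_j$ and $z\mapsto\uphi(T_jz)+ct_j\|z\|^2$ is concave on $B$.
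\end{proposition}

These propositions are proved at the end of the next subsection.

\subsection{Proofs from Section~\ref{sec:main}}

Let $\xi:=\sum_{i=1}^n\delta_{X_i}-nP$ and
\[
\LL(\chi):=\sum_{i=1}^n\psi(X_i)-n\Bigl(\int e^\chi-1\Bigr).
\]
The functional $\LL$ is concave. Since $\log y\le y-1$, its maximum over concave $\chi$ is $\LL(\log\hat f_n)=n\dx(\hat f_n,f)$.

\begin{proof}[Proof of the upper bound in \eqref{main.eq}]
Steps 1 and 2 allow a general $\theta$, for later use.

\emph{Step 1: decomposition.} Partition $D$ into Borel sets $Q_j\subseteq E_j$, and let $n_j$ be the number of observations in $Q_j$. Then $n_j$ is binomial with mean at most $N_j$, and
\begin{equation}\label{decomp}
\LL(\chi)+nH^2=\sum_j\Delta_j,\qquad\Delta_j:=\sum_{i:X_i\in Q_j}\psi(X_i)-2n\int_{Q_j}(e^{\psi/2}-1)\,dP .
\end{equation}
Using $y\le2(e^{y/2}-1)$ for the first two bounds, we have
\begin{equation}\label{three}
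\Delta_j\le\int_{Q_j}\psi\,d\xi\ \ (\text{if }a_j\le a_*),\qquad\Delta_j\le2\int_{Q_j}(e^{\psi/2}-1)\,d\xi,\qquad\Delta_j\le n_js_j+2N_j .
\end{equation}

Let $Z_j:=\sup_{v\in\mathcal C}|\int_{Q_j}v\circ T_j^{-1}d\xi|$. The $\epsilon$-entropy of $\mathcal C$ in the supremum norm is $O(\epsilon^{-d/2})$ \citep{Bronshtein1976}. Symmetrise and condition on the data. When $n_j\ge1$, chaining down to the scale $\epsilon_0=n_j^{-2/d}$ bounds the conditional $L^2$ norm of the symmetrised supremum by a multiple of
\[
n_j\epsilon_0+n_j^{1/2}\int_{\epsilon_0}^2\epsilon^{-d/4}d\epsilon\lesssim\Lambda_n^{1/2}n_j^{1-\alpha}.
\]
Therefore
\begin{equation}\label{Z}
\E Z_j^2\lesssim\Lambda_nN_j^2r_j^2\qquad\text{if }N_j\ge1 .
\end{equation}
If $a_j\le a_*$, then \eqref{good} and \eqref{three} give, for any $\delta>0$,
\begin{equation}\label{goodbd}
\Delta_j\lesssim\begin{cases}\delta N_ja_j^2+Z_j^2/(\delta N_j)+t_jZ_j&\text{if }N_j\ge1,\\ (a_j+t_j)(n_j+N_j)&\text{if }N_j<1.\end{cases}
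\end{equation}

\emph{Step 2: a bound valid for every cell.} Let $K>0$. Maximising $n_js-KN_je^{s/2}$ over $s\ge0$ and using \eqref{three},
\begin{equation}\label{young}
\Delta_j\le KN_je^{s_j/2}+2N_j+2G_j(K),\qquad G_j(K):=n_j\log_+\frac{2n_j}{KN_j}.
\end{equation}
Let $\beta:=1/(2d)$ and suppose $N_j<1$. The size-biased version of $n_j$ has mean at most $2$, so by Jensen's inequality
\[
\E G_j(K)\le N_j\log\Bigl(1+\frac4{KN_j}\Bigr)\lesssim K^{-\beta/2}N_j^{1-\beta/2}.
\]
For such cells $r_j=1$ and $t_j\asymp\theta$. By Lemma~\ref{geom}(ii), $N_j\asymp N(x,t_j)\gtrsim\theta^dnu(x)$ for $x\in E_j^*$. Hence (C1), \eqref{sum} and Lemma~\ref{decay}(i) give
\begin{equation}\label{wet}
\sum_{j:N_j<1}\E G_j(K)\lesssim_\theta K^{-\beta/2}\Bigl\{\sum_{j:N_j<1}N_j+n\int_{\{nu\le1\}}(nu)^{-\beta/2}dP\Bigr\}\lesssim K^{-\beta/2}nR_{n,\theta}(f).
\end{equation}

\emph{Step 3: regular cells.} For the rest of this proof $\theta=1$. Fix $\delta\in(0,1)$ and cover $B$ by $O(\delta^{-d})$ disjoint grid cubes $I$ of side $\delta$. Call a cell with $N_j\ge1$ \emph{regular} if $|\xi(Q_j\cap T_jI)|\le\delta^{d+1}N_j$ for every $I$, and \emph{irregular} otherwise. This depends on the data but not on $\chi$.

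By a fourth moment bound, such a cell is irregular with probability $\lesssim_\delta N_j^{-2}$. Since $G_j(\delta)\le2n_j^2/(\delta N_j)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{irreg}
\E\bigl[\{N_j+G_j(\delta)\}\mathbf 1_{\{j\text{ irregular}\}}\bigr]\lesssim_\delta1\le N_jr_j^2 .
\end{equation}

On $B$, the function $F:=e^{\psi/2}\circ T_j$ is a product of two factors. The first, $e^{(\chi-\ell_j)/2}\circ T_j$, is log-concave and at most $e^{s_j/2}$. The second, $e^{(\ell_j-\phi)/2}\circ T_j$, is bounded and Lipschitz by (C2) and convexity. The boundary of a convex subset of $B$ meets $O(\delta^{1-d})$ cubes. Integrating over the level sets of the first factor, we see that the oscillations of $F$ on the sets $I\cap B$ sum to $O(\delta^{1-d}e^{s_j/2})$. Also $nP(Q_j\cap T_jI)\lesssim\delta^dN_j$, and
\[
\int_{Q_j\cap T_jI}(e^{\psi/2}-1)\,d\xi\le2e^{s_j/2}|\xi(Q_j\cap T_jI)|+nP(Q_j\cap T_jI)\operatorname*{osc}_{I\cap B}F .
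\]
Summing over $I$ and using \eqref{three},
\begin{equation}\label{regbd}
\Delta_j\lesssim\delta N_je^{s_j/2}\qquad\text{for every regular cell}.
\end{equation}

\emph{Step 4: summation.} Use \eqref{goodbd} when $a_j\le a_*$. When $a_j>a_*$, use \eqref{regbd} if the cell is regular, and \eqref{young} with $K=\delta$ if it is irregular or $N_j<1$. This gives
\[
\LL(\chi)+nH^2\le C\delta\Bigl\{\sum_jN_ja_j^2+\sum_{j:a_j>a_*}N_je^{s_j/2}\Bigr\}+S,
\]
where the random variable $S\ge0$ does not depend on $\chi$. By \eqref{sum}, \eqref{Z}, \eqref{wet} and \eqref{irreg}, $\E S\lesssim_\delta\Lambda_nnR_n(f)$. By Proposition~\ref{maximal}, we can fix $\delta=\delta(d)$ so that
\begin{equation}\label{key}
\LL(\chi)+nH(\chi)^2/2\le S\qquad\text{whenever }H(\chi)\le h_0 .
\end{equation}

If $H(\log\hat f_n)\le h_0$, this gives $n\dx(\hat f_n,f)\le S$. Otherwise, let $C_n\subseteq D$ be the convex hull of the data, and consider the following path of concave functions. First interpolate linearly from $\log\hat f_n$ to the restriction of $\phi$ to $C_n$. Then take the restriction of $\phi$ to $C_n+\rho B$, with $\rho$ increasing from $0$ to $\infty$. Restrictions of $\phi$ have $\LL\ge0$, so by concavity $\LL\ge0$ along the whole path. Also $H$ varies continuously and tends to $0$. Some point of the path therefore has $H=h_0$, and \eqref{key} gives $S\ge nh_0^2/2$.

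In both cases $\min\{\dx(\hat f_n,f),h_0^2/2\}\le S/n$. By Lemma~\ref{ustat}, $\E\{\dx(\hat f_n,f)-C\}_+\lesssim1/n\lesssim R_n(f)$, and the upper bound follows.
\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{main.eq}]
With probability $2^{-n}$ all the data lie in a given half-space of probability $1/2$, and then $\hel(\hat f_n,f)\ge1/2$. We may therefore assume that $n$ exceeds a constant $n_0(d)$.

Take $\theta=1$ and $\J:=\{j:t_j\le t_*\}$. For $j\in\J$ we have $N_j\asymp t_j^{-1/\alpha}\ge1$, so $\J$ is finite. By (C1), (C3) and Lemma~\ref{decay}(iii),
\begin{equation}\label{dry}
\sum_{j\in\J}N_jt_j^2\asymp nR_n(f).
\end{equation}
Put $m_j:=2$ if $d\le4$ and $m_j:=\lceil N_j\rceil$ if $d\ge5$. In the ball $cB$ of (C1), choose $m_j$ disjoint balls with centres $z_{jk}$ and radius $\rho_j\asymp m_j^{-1/d}$. Fix a smooth, non-zero $w:\R^d\to[0,1]$ supported in $B/2$, and define
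\[
w_{jk}(T_jz):=c't_j\rho_j^2\,w\bigl((z-z_{jk})/\rho_j\bigr).
\]
These functions have disjoint compact supports. If $c'$ is small, Proposition~\ref{barrier} shows that $\uphi+\sum\epsilon_{jk}w_{jk}$ is locally concave, hence concave, on $D$ for all $\epsilon_{jk}\in[-1,1]$. For $\eta\in(0,1)$ let
\begin{equation}\label{pert}
\psi:=\eta\Bigl(-\sigma+\sum_{j\in\J}\sum_{k\le m_j}\epsilon_{jk}w_{jk}\Bigr).
\end{equation}
Then $\chi:=\phi+\psi$, extended by $-\infty$ outside $D$, is a convex combination of two concave functions. Moreover $\psi\le1$, and $\int\psi^2dP\lesssim\eta^2R_n(f)$ by Proposition~\ref{barrier} and Lemma~\ref{decay}(i). Since $e^y-1-y\le y^2$ for $y\le1$,
\[
n\dx(\hat f_n,f)\ge\LL(\chi)\ge\int\psi\,d\xi-C\eta^2nR_n(f).
\]

Take $\epsilon_{jk}$ to be the sign of $\xi_{jk}:=\int w_{jk}\,d\xi$. Write $b_j:=t_j\rho_j^2$ and $\nu_j:=N_j/m_j\gtrsim1$. As $f\asymp f(x_j)$ on $E_j$ and $w$ is not constant on $B$, we have $\E\xi_{jk}^2\asymp b_j^2\nu_j$ and $\E\xi_{jk}^4\lesssim b_j^4\nu_j^2$. By H\"older's inequality, $\E|\xi_{jk}|\gtrsim b_j\nu_j^{1/2}$. For either choice of $m_j$ this gives
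\[
\sum_{k\le m_j}\E|\xi_{jk}|\gtrsim t_jN_j^{1-\alpha}\asymp N_jt_j^2 .
\]
The function $\sigma$ is deterministic, so $\E\int\sigma\,d\xi=0$. By \eqref{dry}, $\E\dx(\hat f_n,f)\ge(c\eta-C\eta^2)R_n(f)$, and it remains to choose $\eta$ small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{crit}]
Use Steps 1 and 2 above with the given $\theta$. If $a_j\le\theta a_*$, apply \eqref{goodbd} with $\delta=\theta$, bounding $a_j+t_j$ by $2\theta$ when $N_j<1$. By \eqref{sum} and \eqref{Z}, the terms that do not involve $\chi$ have total expectation $\lesssim\theta nR_{n,\theta}(f)$.

If $a_j>\theta a_*$, apply \eqref{young} with $K\ge4$ to get $\Delta_j\le(K+2)N_je^{s_j/2}+2G_j(K)$. Now $G_j(K)$ vanishes unless $n_j>2N_j$, so $G_j(K)\le8(n_j-N_j)_+^2/(KN_j)$. For $N_j\ge1$ this gives $\E G_j(K)\le8/K\le8N_jr_j^2/K$. Together with \eqref{wet}, it lets us choose $K=K(d,\theta)$ with $\sum_j\E G_j(K)\le\theta nR_{n,\theta}(f)$.

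By \eqref{decomp} and Proposition~\ref{maximal}, there is then a random variable $S'\ge0$ with $\E S'\lesssim\theta R_{n,\theta}(f)$ such that
\[
\dx(\hat f_n,f)\le S'+C_\theta\,\hel(\hat f_n,f)\qquad\text{if }\hel(\hat f_n,f)\le h_0^2 .
\]
On the complementary event, $\dx\le C'\hel/h_0^2+(\dx-C')_+$ for any $C'>0$. With $C'=C+1/\theta$, Lemma~\ref{ustat} bounds the expectation of the last term by a multiple of $\theta/n$. Hence
\[
cR_n(f)\le\E\dx(\hat f_n,f)\le C\theta R_{n,\theta}(f)+C_\theta\,\E\hel(\hat f_n,f),
\]
and we take $c_0:=c/(2C)$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{main}]
For $d\le3$, Lemma~\ref{refine} shows that the hypothesis of Proposition~\ref{crit} holds with $\theta$ depending only on $d$. Combine this with \eqref{losses} and \eqref{main.eq}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Lemma~\ref{stable} gives $R_n(g)\lesssim R_n(f)$ for $g\in\F(f,n)$, so the upper bound follows from Theorem~\ref{main}. The minimax risk in the statement is non-increasing in $n$ and $R_{n_0}(f)\asymp1$. For the lower bound we may therefore assume that $n\ge n_0$, so that \eqref{dry} holds. Here $\alpha=1/2$, so $N_jt_j^2\asymp1$ for $j\in\J$ and $\#\J\asymp nR_n(f)$.

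For $j\in\J$, $k\in\{1,2\}$ and $b\in(0,1]$, we have $\int(e^{\eta bw_{jk}}-1)e^{-\eta\sigma}dP\asymp\eta bt_jN_j/n$. So we can choose $b_{j1},b_{j2}\in[c,1]$ for which the two integrals are equal. For $\omega\in\{1,2\}^{\J}$, define $\chi_\omega$ by \eqref{pert} with $\epsilon_{jk}:=b_{jk}\mathbf 1_{\{k=\omega_j\}}$.

The mass $Z:=\int e^{\chi_\omega}$ does not depend on $\omega$, and $|Z^{1/2}-1|^2\le H(\chi_\omega)^2\lesssim\eta^2R_n(f)$. For small $\eta$, the densities $g_\omega:=e^{\chi_\omega}/Z$, modified on $\partial D$, thus lie in $\F(f,n)$. On $T_j(cB)$ the density $g_\omega$ depends only on $\omega_j$. Changing $\omega_j$ alters it only there, by a squared Hellinger distance $\asymp\eta^2t_j^2N_j/n\asymp\eta^2/n$. For a small constant $\eta$, Assouad's lemma \citep[Theorem~2.12]{Tsybakov2009} gives a lower bound of order $\#\J/n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{maximal}]
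By affine invariance, assume that $f$ is isotropic. If $h_0$ is small, \eqref{iso} and the first part of Lemma~\ref{reg} show that $|\chi|\le C$ on a ball $cB$. For any $x$, concavity then gives $\chi\ge\{\chi(x)-C\}/2$ on $(x+cB)/2$. Since $\int e^\chi\le4$, this bounds $\chi(x)$ from above. Thus, for a constant $C_1$,
\[
\sup\chi\le C_1,\qquad\chi(0)\ge-C_1,\qquad\phi(0)\ge-C_1 .
\]
Let $m_0:=\lceil2C_1+C_0+2\rceil$. The cells with $a_j>\eta$ and $s_j\le m_0$ contribute at most $e^{m_0/2}\eta^{-2}\sum_jN_ja_j^2\lesssim\eta^{-2}nH^2$. Every $s_j$ is finite, so it suffices to prove that
\begin{equation}\label{weak}
\sum_{j:\,s_j>m}P(E_j^*)\lesssim m^{2d}e^{-m}H^2\qquad\text{for all integers }m\ge m_0 .
\end{equation}

Suppose $s_j>m$ and choose $x\in E_j$ with $\psi(x)>m$. Put $L:=m-2C_1-C_0-1\ge1$. Then $\phi(x)+L\le C_1-m+L\le\phi(0)-1$. So there is $y=\lambda x$, with $\lambda\in(0,1)$, such that $\phi(y)=\phi(x)+L$. We record three facts about $y$.

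First, $\chi(y)\ge\min\{\chi(0),\chi(x)\}\ge\chi(x)-2C_1$, so $\psi(y)>C_0$.

Second, put $b:=\phi(0)-\phi(y)\ge1$. Concavity gives $b\le\lambda(b+L)$, so $\lambda\ge1/(1+L)$.

Third, let $z\in M(x,1)$ or $z=x-y$. In the first case $y\pm\lambda z$ lies on the segment $[0,x\pm z]$, and in the second it lies on $[0,x]$. In both cases $\phi(y\pm\lambda z)\ge\phi(y)-L-1$. By Lemma~\ref{geom}(ii) and the second fact, $z\in2(1+L)^2M(y,1)$.

Now let $\tilde E_k=\tilde T_k(B)$ be a unit cell containing $y$, with tildes marking quantities for the unit cells. The first fact and \eqref{good} give $\tilde a_k>a_*$. The third fact and (C3) give
\[
E_j^*\subseteq x+CM(x,1)\subseteq y+Cm^2M(y,1)\subseteq\tilde T_k(Cm^2B).
\]
On $E_j^*$ we have $f\asymp e^{-L}f(y)\asymp e^{-m}f(\tilde x_k)$. By bounded overlap, the sum of $P(E_j^*)$ over all $j$ assigned to a given $k$ is $\lesssim m^{2d}e^{-m}P(\tilde E_k^*)$. Since $\sum_{k:\tilde a_k>a_*}P(\tilde E_k^*)\lesssim H^2$, this proves \eqref{weak}.
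\end{proof}

\begin{proof}[Proof of Proposition~\ref{barrier}]
\emph{Construction.} Let $\K:=\{(x,y)\in\R^{d+1}:y\le\phi(x)\}$, and call $t(\zeta):=\phi(x)-y$ the depth of $\zeta=(x,y)$. Call a non-degenerate ellipsoid $\mathcal E\subseteq\K$ with centre $\zeta=(x,y)$ \emph{admissible} if the last coordinate of each of its points is within $1$ of $y$. With $m:=1/\alpha-1\ge1$, define its score by
\[
J(\mathcal E):=\log n+\phi(x)+\log|\mathcal E|+m\log t(\zeta)+t(\zeta).
\]
Let $\uphi(x)$ be the supremum of those $y$ for which some admissible ellipsoid centred at $(x,y)$ has non-negative score.

Write $\mathcal E=\zeta+SB'$, where $B'$ is the unit ball of $\R^{d+1}$ and $S$ is symmetric and positive definite. The admissible pairs $(\zeta,S)$ form a convex set, and $J$ is concave on it. Hence $\uphi$ is concave. Clearly $\uphi\le\phi$.

\emph{Size of $\sigma$.} Let $V(x,t)$ be the largest volume of an admissible ellipsoid centred at $\zeta=(x,\phi(x)-t)$. It is non-decreasing in $t$. Let $t\le1$, and let $p$ be a supergradient of $\phi$ at $x$. By Lemma~\ref{geom}(i) and (ii), the symmetric convex set $\{(z,w):|w|\le1,\ \zeta\pm(z,w)\in\K\}$ lies between
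\[
\{z\in\tfrac12M(x,t),\ |w-p^\top z|\le t/2\}\quad\text{and}\quad\{z\in2M(x,t),\ |w-p^\top z|\le t\}.
\]
John's theorem gives $V(x,t)\asymp t|M(x,t)|$. So the best score $J^*(x,t)$ at depth $t$ satisfies
\[
J^*(x,t)=\log\{N(x,t)t^{1/\alpha}\}+O(1)\qquad\text{for }t\le1,
\]
and $J^*(x,t)-m\log t-t$ is non-decreasing on $(0,\infty)$. If $\tau(x)<1$, then $J^*(x,\tau(x))=O(1)$, and therefore $\sigma(x)\asymp\tau(x)$. For any $x$ and $t\ge1$, we have $J^*(x,t)\ge\log\{nu(x)\}+t-C$, so $\sigma\lesssim1+\log_+\{1/(nu)\}$. This proves the first assertion.

\emph{Strong concavity.} By (C3), we can choose $t_*$ so that $t_j\le t_*$ implies $\tau<1$, and hence $\sigma\asymp t_j$, on $E_j$. Fix such a $j$, and pass to the coordinates $(z,w)$ given by $x=T_jz$ and $y=\ell_j(x)+t_jw$. In these coordinates $\K\subseteq\{w\le0\}$, and $y$ is an affine function whose gradient $Y$ satisfies $\|Y\|\lesssim1$ by (C2). From now on we parametrise ellipsoids as $\zeta+SB'$ in the new coordinates. Admissibility means that $\zeta+SB'\subseteq\K$ and $\|SY\|\le1$. Since $\phi(x)=y+t(\zeta)$, the score is
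\begin{equation}\label{score}
J(\zeta,S)=\text{const}+Y^\top\zeta+\log\det S+m\log t(\zeta)+2t(\zeta).
\end{equation}

Let $z\pm h\in B$ with $h\ne0$. Choose admissible pairs $(\zeta_\pm,S_\pm)$ with non-negative score and centres $\zeta_\pm=(z\pm h,w_\pm)$, whose depths $t_\pm\asymp t_j$ are as close as we please to $\sigma(T_j(z\pm h))$. After shrinking $S_\pm$, both scores are zero.

All eigenvalues of $S_\pm$ are $\asymp1$. Indeed, Lemma~\ref{geom}(ii) and (C3) bound the extent of the ellipsoids in the $z$ directions. Their extent in the $w$ direction is bounded because $-C\le w_\pm$ and $\K\subseteq\{w\le0\}$. Finally, a score of zero forces $\det S_\pm\asymp(N_jt_j^{1/\alpha})^{-1}\asymp1$.

Let $(\zeta,S)$ be the midpoint of the two pairs, and put
\[
v:=(\zeta_+-\zeta_-)/2,\qquad\delta:=\|S_+-S_-\|+|t_+-t_-|/t_j,
\]
so that $\|h\|\le\|v\|\lesssim1$. We claim that some admissible ellipsoid centred at $\zeta$, with all semi-axes $\asymp1$, has score $\gtrsim\|v\|^2$.

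We have $t(\zeta)\ge(t_++t_-)/2$, and $\log$ and $\log\det$ are strongly concave on bounded sets. Hence $J(\zeta,S)\gtrsim\delta^2$. This proves the claim if $\delta\ge c_1\|v\|$, where $c_1$ is a small constant chosen next.

Suppose instead that $\delta<c_1\|v\|$. Subtracting the two equations $J(\zeta_\pm,S_\pm)=0$ and using \eqref{score} gives $|Y^\top v|\lesssim\delta$. The matrix $S_0:=(1-C\delta)S$ satisfies $S_0B'\subseteq S_\pm B'$, so $\zeta\pm v+S_0B'\subseteq\K$. By convexity, $\K$ contains the stretched ellipsoid
\[
\zeta+(S_0+v\hat v^\top)B',\qquad\text{where }\hat v:=S_0^{-1}v/\|S_0^{-1}v\|.
\]
Its determinant is $(1+\|S_0^{-1}v\|)\det S_0$. It becomes admissible after shrinking about $\zeta$ by the factor $1+|Y^\top v|$. The resulting score is at least $J(\zeta,S)+c\|v\|-C\delta$, which is $\gtrsim\|v\|\gtrsim\|v\|^2$ if $c_1$ is small. The semi-axes are bounded above and their product is bounded below. This proves the claim.

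Raise the centre of the ellipsoid in the claim by a small $\epsilon$ in the $w$ direction, and scale it by $1-C\epsilon$. The new ellipsoid lies inside the old one and is admissible. Its score is lower by $O(\epsilon)$, so it is still non-negative for $\epsilon=c\|h\|^2$. Therefore
\[
\uphi(T_jz)\ge\tfrac12\bigl\{\uphi(T_j(z+h))+\uphi(T_j(z-h))\bigr\}+ct_j\|h\|^2 .
\]
So the continuous function $\uphi(T_jz)+ct_j\|z\|^2$ is midpoint concave on $B$, and hence concave.
\end{proof}

\subsection{Proofs from Sections~\ref{sec:poly} and \ref{sec:smooth}}

\begin{proof}[Proof of Theorem~\ref{oracle}]
(i) For $\nu>0$, let $\varepsilon(\nu):=\nu^{-1}\log^d(e^d+\nu)$ if $d\le4$, and $\varepsilon(\nu):=\nu^{-4/d}$ if $d\ge5$. The function $\nu\varepsilon(\nu)$ is concave and increasing. Let $g=\sum_ip_ig_i\in\G_k$. Apply Lemma~\ref{stable} on each simplex with $p_i>0$, and use $\tau\le1$ elsewhere. By Lemma~\ref{simplex} and Jensen's inequality,
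\begin{equation}\label{mix}
R_\nu(f)\lesssim\sum_ip_iR_{\nu p_i}(g_i)+\hel(f,g)\lesssim\varepsilon(\nu/k)+\hel(f,g).
\end{equation}
For $1\le K\le n$, combine Theorem~\ref{main}, Lemma~\ref{decay}(ii) and \eqref{mix} with $\nu=n/K$. For some constant $C_2\ge1$,
\[
\E\dx(\hat f_n,f)\le C_2\Lambda_nK^{-c}\bigl\{K\varepsilon(n/k)+\hel(f,g)\bigr\}.
\]
The choice $K:=(C_2\Lambda_n)^{1/c}$ proves (i) if this $K$ is at most $n$. If not, then $\E\dx(\hat f_n,f)\lesssim1\lesssim K\varepsilon(n/k)$ by Lemma~\ref{ustat}.

(ii) For the uniform density on the standard simplex, $M(x,1)\subseteq\prod_i[-x_i,x_i]$. Integrating $r(nu)^2$ over $[n^{-1/d},1/d]^d$ gives $R_n(f)\gtrsim n^{-1}\log^dn$ for large $n$, and hence for all $n\ge d+1$. Now apply Theorem~\ref{main}.

Next let $d\ge5$ and $f=\sum_ip_ig_i$. In the interior of the $i$th simplex, the region $M(x,t)$ for $f$ contains the region $M(x,1)$ for $g_i$, for every $t$. So for all $\theta$,
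\[
R_{n,\theta}(f)\le\sum_ip_iR_{np_i}(g_i)\lesssim(k/n)^{4/d}.
\]
Since $R_n(f)\gtrsim n^{-4/d}$, Proposition~\ref{crit} applies with $\theta=ck^{-4/d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smooth}]
(i) Constants in this part may depend on $\kappa$. We have $f(x)\lesssim e^{-\|x\|^2/2}$, $\|\nabla\phi(x)\|\lesssim\|x\|$ and
\[
ct^{1/2}(1+\|x\|)^{-1}B\subseteq M(x,t)\subseteq t^{1/2}B .
\]
Note that $2/\gamma=1/\alpha+d/2$. The second inclusion and \eqref{between} with $t=n^{-\gamma/2}$ give $\tau\gtrsim n^{-\gamma/2}$. The first inclusion and $\tau(x)\le N(x,\tau(x))^{-\alpha}$ give $\tau(x)^2\lesssim\{(1+\|x\|)^d/(nf(x))\}^\gamma$. As $\gamma<1$, integration yields $R_n(f)\asymp n^{-\gamma}$, and Theorem~\ref{main} applies.

(ii) The upper bound follows from (i). For the lower bound, fix $\delta\in(0,1/4)$; constants below do not depend on $\delta$. Let $a:\R\to[\delta,2/\delta]$ be continuous and $1$-periodic, with mean $1$, and equal to $\delta$ outside $[0,\delta]+\mathbb Z$. Put $b:=n^{-1/(2d)}$, define $v$ by $v(0)=v'(0)=0$ and $v''(s)=a(s/b)$, and let
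\[
f(x)\propto\exp\Bigl\{-v(x_1)-\frac12\sum_{i\ge2}x_i^2\Bigr\}.
\]
A dilation of $f$ belongs to $\mathcal S_\kappa$ with $\kappa=2/\delta^2$. Since $|v'(s)-s|\le1$, we have $f(x)\lesssim e^{\|x\|-\|x\|^2/2}$ and $\|\nabla\phi(x)\|\le1+\|x\|$.

For $|z|\ge b$ we have $v(s+z)+v(s-z)-2v(s)\ge z^2/4$. Thus $M(x,b^2)\subseteq[-2b,2b]^d$ and $N(x,b^2)\lesssim n^{1/2}$. By \eqref{between}, $\tau\gtrsim b^2$, so $R_n(f)\gtrsim b^4=n^{-2/d}$.

Take $\theta:=\delta^6$ and $\omega(x):=1+(1+\|x\|)^2f(x)^{-2/d}$. For all $x$ and $t$, inscribing a box gives $|M(x,t)|\gtrsim\delta^{1/2}t^{d/2}(1+\|x\|)^{-d}$. Hence
\[
\tau_\theta^2\lesssim\theta\delta^{-1/d}b^4\omega .
\]
We use this on $\Omega:=\{x:x_1/b\in[-\delta,2\delta]+\mathbb Z\}$, for which $\int_\Omega\omega f\lesssim\delta$.

For $x\notin\Omega$, define $t$ by $t^2=\theta\delta^{1/d}b^4$. Then $(t/\delta)^{1/2}\le\delta b$, so $v''=\delta$ within distance $(t/\delta)^{1/2}$ of $x_1$. It follows that $|M(x,t)|\gtrsim\delta^{-1/2}t^{d/2}(1+\|x\|)^{-d}$, and \eqref{between} gives $\tau_\theta(x)\lesssim t\omega(x)$. Since $d\ge5$, we have $\int\omega^2f\lesssim1$. Altogether,
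\[
\theta R_{n,\theta}(f)\lesssim(\delta^{1-1/d}+\delta^{1/d})b^4\lesssim\delta^{1/d}R_n(f).
\]
Proposition~\ref{crit} therefore applies for a small enough $\delta=\delta(d)$.

(iii) By Theorem~\ref{main} and Lemma~\ref{refine}, it suffices to show that $\int u^{-4/7}dP\lesssim_L1$. We use the following bound on the wet part \citep{BL1988}: for a convex body $K\subseteq\R^3$ and $a>0$,
\[
\bigl|\{x\in K:|(K-x)\cap(x-K)|\le a\}\bigr|\lesssim(a|K|)^{1/2}.
\]
In the notation of the proof of Lemma~\ref{tail}, \eqref{Y} gives
\[
P(u\le\epsilon)\le\int_0^{\max f}\bigl|\{x\in K_v:Y(x,v)\le C\epsilon\}\bigr|\,dv .
\]
If $x\in K_v$, then $K_{v/e}$ contains the ball of radius $v/(2L)$ about $x$. So the integrand vanishes unless $v\lesssim_L\epsilon^{1/4}$. By \eqref{iso}, $|K_{v/e}|\lesssim v^{-1/4}$, so the integrand is $\lesssim\epsilon^{1/2}v^{-5/8}$. Hence $P(u\le\epsilon)\lesssim_L\epsilon^{19/32}$. As $19/32>4/7$, the proof is complete.
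\end{proof}

\section{Appendix}

\subsection{Auxiliary results on cells}

\begin{lemma}\label{geom}
Let $x\in D$, $t\in(0,1]$ and $M:=M(x,t)$. Let $\ell\ge\phi$ be affine with $\ell(x)=\phi(x)$.

(i) On $x+M$ we have $0\le\ell-\phi\le t$ and $|\ell-\phi(x)|\le1$.

(ii) Let $L\ge1$. If $\phi(x+z)+\phi(x-z)\ge2\phi(x)-Lt$ and $\phi(x\pm z)\ge\phi(x)-L$, then $z\in LM$. In particular, $M\subseteq M(x,t')\subseteq(t'/t)M$ for $t\le t'\le1$.

(iii) If $h\in M/2$, then $x+h\in D$ and $M/4\subseteq M(x+h,t)\subseteq3M$.
\end{lemma}

\begin{proof}
The function $q(z):=\ell(x+z)-\phi(x+z)$ is convex and non-negative, with $q(0)=0$. For $z\in M$ we have $q(z)+q(-z)\le t$ and $\ell(x\pm z)\ge\phi(x)-1$, which gives (i). Part (ii) follows from concavity along the segment $[x-z,x+z]$.

For (iii), note that $x+h$ is interior to $x+M\subseteq\{f>0\}$. If $z\in M/2$, then $h\pm z\in M$. Hence $q(h+z)+q(h-z)-2q(h)\le2t$ and $\phi(x+h\pm z)\ge\phi(x+h)-2$. By (ii), $z\in2M(x+h,t)$.

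Conversely, let $z\in M(x+h,t)$. Then $q(h+z)+q(h-z)\le t+2q(h)\le2t$ and $\phi(x+h\pm z)\ge\phi(x)-2$. Write $\pm\frac23z=\frac23(h\pm z)+\frac13(-2h)$. Convexity gives $q(\frac23z)+q(-\frac23z)\le2t$ and $\phi(x\pm\frac23z)\ge\phi(x)-2$. By (ii), $\frac23z\in2M$.
\end{proof}

\begin{lemma}\label{cover}
For all $f\in\F_d$, $n>0$ and $\theta\in(0,1]$, there exist cells satisfying (C1)--(C3).
\end{lemma}

\begin{proof}
This is the usual packing argument for Macbeath regions. Put $M_x:=M(x,\tau_\theta(x))$ and let $x'\in x+M_x/2$. Lemma~\ref{geom} gives $N(x',\tau_\theta(x))\asymp N(x,\tau_\theta(x))$, so $\tau_\theta(x')\asymp\tau_\theta(x)$ by \eqref{between}. Using Lemma~\ref{geom} again, $L^{-1}M_x\subseteq M_{x'}\subseteq LM_x$ for some $L=L(d)$.

Let $\epsilon:=\{8d^{1/2}(1+L^2)\}^{-1}$. Choose a maximal family of points $x_j\in D$ for which the sets $x_j+\epsilon M_{x_j}$ are disjoint; it is countable. By John's theorem, choose $A_j$ with $8A_jB\subseteq M_{x_j}\subseteq8d^{1/2}A_jB$.

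For any $x\in D$, the set $x+\epsilon M_x$ meets some $x_j+\epsilon M_{x_j}$. Then $M_x\subseteq L^2M_{x_j}$, so $x\in x_j+\epsilon(1+L^2)M_{x_j}\subseteq E_j$. Next, $E_j^*\subseteq x_j+M_{x_j}/2$. So for those $j$ with $x\in E_j^*$, the disjoint sets $x_j+\epsilon M_{x_j}$ lie in $x+LM_x$ and have volume $\gtrsim|M_x|$. There are at most $C$ of them. This proves (C1). Properties (C2) and (C3) follow from Lemma~\ref{geom}, the first paragraph, and $N_j\asymp N(x_j,t_j)$.
\end{proof}

\begin{lemma}\label{reg}
Let $v:4B\to[-\infty,\infty)$ be concave, and suppose $|v|\le b$ outside a set of volume at most $|B/2|/4$. Then $|v|\le3b$ on $2B$, and $v$ is $6b$-Lipschitz on $B$. Consequently \eqref{good} holds whenever $a_j\le a_*$, for a small enough $a_*=a_*(d)$.
\end{lemma}

\begin{proof}
For $z\in3B$, there is $w\in B$ such that neither of $z\pm w$ is exceptional, so $v(z)\ge-b$. For $z\in2B$, there is $w\in B/2$ such that $z+w$ is not exceptional, so $v(z)\le2v(z+w)-v(z+2w)\le3b$. The Lipschitz bound follows from concavity.

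By Markov's inequality and (C2), $|e^{\psi/2}-1|\circ T_j\le Ca_j$ outside a subset of $4B$ of volume at most $|B/2|/4$. If $Ca_*\le1/2$, then $|\chi-\ell_j|\circ T_j\lesssim a_j+t_j$ off that subset. Apply the first part to $(\chi-\ell_j)\circ T_j$ and to $(\phi-\ell_j)\circ T_j$.
\end{proof}

\subsection{Auxiliary results on $R_n$}

For $\epsilon\in(0,1]$, let $W(\epsilon):=\int\min(1,\epsilon/u)\,dP$. Since $u\le e$ and $\tau^2\ge r(nu)^2\ge\min\{1,1/(nu)\}$,
\begin{equation}\label{W}
W(\epsilon)\ge\epsilon/e,\qquad W(1/n)\le R_n(f)\quad\text{for }n\ge1 .
\end{equation}
Recall that $\beta=1/(2d)$.

\begin{lemma}\label{tail}
For all $\epsilon,s\in(0,1]$, we have $P(u\le s\epsilon)\lesssim s^\beta W(\epsilon)$.
\end{lemma}

\begin{proof}
For $0<v<\max f$, let $K_v:=\{f\ge v\}$ and $w(v):=v|K_v|$. For $x\in K_v$, put
\[
Y(x,v):=v\,\bigl|(K_{v/e}-x)\cap(x-K_{v/e})\bigr| .
\]
Let $X\sim P$, let $U$ be independent and uniform on $(0,1)$, and set $V:=Uf(X)$. Then $(X,V)$ is uniform under the graph of $f$. By Lemma~\ref{geom}(ii),
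\begin{equation}\label{Y}
Uu(X)\le Y(X,V)\le U\{2+2\log(1/U)\}^du(X)\le Cu(X).
\end{equation}
Hence $\P(Y\le\epsilon)\le W(\epsilon)$ and $P(u\le s\epsilon)\le\P(Y\le Cs\epsilon)$. The lemma is trivial if $Cs>1$. So it suffices to prove that $\P(Y\le a)\lesssim(a/\epsilon)^\beta W(\epsilon)$ for $a\le\epsilon$.

Fix $v$. Let $\pi_v(a)$ be the fraction of $K_v$ on which $Y(\cdot,v)\le a$, and let $Y_v^*:=\sup_xY(x,v)$. The average of $|(K_v-x)\cap(x-K_v)|$ over $x\in K_v$ is $2^{-d}|K_v|$, so $Y_v^*\ge2^{-d}w(v)$.

By the Brunn--Minkowski inequality, $Y(\cdot,v)^{1/d}$ is concave on $K_v$. A second application shows that $b\mapsto1-\{1-\pi_v(b^d)\}^{1/d}$ is convex for $0\le b^d<Y_v^*$. This function vanishes at $0$ and lies between $\pi_v(b^d)/d$ and $\pi_v(b^d)$. Therefore $\pi_v(a)\le d(a/a')^{1/d}\pi_v(a')$ for $a\le a'<Y_v^*$.

If $Y_v^*>\epsilon$, take $a'=\epsilon$. Otherwise $w(v)\le2^d\epsilon$, and letting $a'\uparrow Y_v^*$ gives $\pi_v(a)\le\min\{1,d(a/Y_v^*)^{1/d}\}$. In either case,
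\[
\pi_v(a)\lesssim(a/\epsilon)^\beta\pi_v(\epsilon)+\{a/w(v)\}^\beta\mathbf 1_{\{w(v)\le2^d\epsilon\}} .
\]

The density of $\log V$ is $y\mapsto w(e^y)$. It is log-concave by Pr\'ekopa's theorem, and its supremum is $\gtrsim1$ by \eqref{iso} and affine invariance. A log-concave density on $\R$ composed with its quantile function is concave \citep[Proposition~A.1]{Bobkov1996}. So the value of this density at its $p$th quantile is $\gtrsim\min(p,1-p)$, and $\P\{w(V)\le b\}\lesssim b$. Averaging the last display over $V$ gives
\[
\P(Y\le a)\lesssim(a/\epsilon)^\beta\{\P(Y\le\epsilon)+\epsilon\}\lesssim(a/\epsilon)^\beta W(\epsilon).\qedhere
\]
\end{proof}

\begin{lemma}\label{decay}
Let $n\ge1$.

(i) $\int_{\{nu\le1\}}(nu)^{-\beta/2}dP+\int\log_+^2\{1/(nu)\}\,dP\lesssim R_n(f)$.

(ii) $R_n(f)\lesssim K^{-c}R_{n/K}(f)$ for $1\le K\le n$.

(iii) For each $t_0>0$ there is $n_0(d,t_0)$ such that $R_n(f)\lesssim_{t_0}\int_{\{\tau\le t_0\}}\tau^2dP$ for $n\ge n_0$.
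\end{lemma}

\begin{proof}
Lemma~\ref{tail} and \eqref{W} give $P(nu\le s)\lesssim s^\beta R_n(f)$ for $s\le1$, which implies (i).

Let $\tau'$ be the function $\tau$ for sample size $n/K$. By \eqref{between}, $\tau\le\tau'\le K^{1/2}\tau$. If $\tau'(x)<1$, then at the point $x$,
\[
K(\tau')^{-1/\alpha}=N(x,\tau')\le(\tau'/\tau)^dN(x,\tau)=(\tau'/\tau)^d\tau^{-1/\alpha}.
\]
If $\tau'(x)=1$ and $nu(x)\ge K^{1/2}$, then $\tau\le(\tau^dK^{1/2})^{-\alpha}$. In both cases $\tau\le K^{-c}\tau'$. By Lemma~\ref{tail} with $\epsilon=K/n$, the remaining points have probability $\lesssim K^{-\beta/2}R_{n/K}(f)$. This proves (ii).

Finally,
\[
R_{n/K}(f)\le P(\tau>t_0)+K\int_{\{\tau\le t_0\}}\tau^2dP\le t_0^{-2}R_n(f)+K\int_{\{\tau\le t_0\}}\tau^2dP .
\]
Substitute this into (ii), and take $K=n_0$ large enough to absorb the term $t_0^{-2}R_n(f)$.
\end{proof}

\begin{lemma}\label{stable}
Let $f,g\in\F_d$ and $n,p>0$, and let $\tau$ correspond to $(f,n)$. Then
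\[
\int_{D_g}\tau^2f\lesssim pR_{np}(g)+\int_{D_g}\bigl\{f^{1/2}-(pg)^{1/2}\bigr\}^2 .
\]
In particular, $R_n(f)\lesssim R_n(g)+\hel(f,g)$.
\end{lemma}

\begin{proof}
Set $\tau:=1$ outside $D_f$. Take the cells for $(g,np,1)$, and let $\chi:=\log(f/p)$. We claim that $\tau\lesssim a_j+t_j$ on $E_j$. This is trivial if $a_j>a_*$. Otherwise let $x\in E_j$ and $t:=\min(1,a_j+t_j)$. By \eqref{good}, (C2) and Lemma~\ref{geom}(ii), the region $M(x,t)$ for $f$ contains $cA_jB$, and $f(x)\asymp pg(x_j)$. So $nf(x)|M(x,t)|\gtrsim N_j$, and \eqref{between} proves the claim.

Summing over the cells bounds $\int\tau^2pg$ as required. To finish, use $\tau\le1$ and $f\le2pg+2\{f^{1/2}-(pg)^{1/2}\}^2$.
\end{proof}

\begin{lemma}\label{refine}
Let $d\le3$, $n\ge1$ and $\theta\in(0,1]$. Then
\[
\theta R_{n,\theta}(f)\lesssim\theta^{(4-d)/(4+d)}R_n(f),\qquad R_n(f)\lesssim\int(nu)^{-4/(d+4)}dP .
\]
\end{lemma}

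\begin{proof}
Take the cells for $(f,n',1)$ with $n'\le n$, while $\tau_\theta$ and $N(x,t)$ still refer to sample size $n$. Put $q:=\theta r(nP(E_j^*))/t_j$. We show that
\begin{equation}\label{ref}
\int_{E_j}\tau_\theta^2\,dP\lesssim t_j^2q^{8/(d+4)}P(E_j^*).
\end{equation}
Since $\tau_\theta\lesssim t_j$ on $E_j$, we may assume that $q\le1$. Let $s\in[q,1]$ and $h:=(q/s)^{2/d}$.

The function $v:=(\ell_j-\phi)\circ T_j$ is convex and $Ct_j$-Lipschitz on $2B$. Integrating along lines in a coordinate direction $e_i$ gives
\[
\int_B\{v(z+he_i)+v(z-he_i)-2v(z)\}\,dz\lesssim t_jh^2 .
\]
So all $d$ of these second differences are at most $st_j$, except on a subset of $B$ of volume $\lesssim h^2/s$. For $z$ outside that subset and $x=T_jz$, the convex set $M(x,st_j)$ contains the points $\pm chA_je_i$. Thus $N(x,st_j)\gtrsim h^dnP(E_j^*)$, and \eqref{between} gives $\tau_\theta(x)\lesssim st_j$.

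With $s_0:=q^{4/(d+4)}$, the average of $(\tau_\theta/t_j)^2$ over $E_j$ is therefore at most a multiple of
\[
s_0^2+\int_{s_0}^1(q/s)^{4/d}ds\lesssim s_0^2,
\]
where we used $d<4$. This proves \eqref{ref}.

For the first assertion, take $n'=n$, so that $q\asymp\theta$. For the second, take the unit cells and $\theta=1$, so that $q\asymp r(nu)\le(nu)^{-1/2}$ on $E_j^*$.
\end{proof}

\begin{lemma}\label{simplex}
Let $f$ be a log-affine density on a simplex. For all $\nu>0$, we have $R_\nu(f)\lesssim\nu^{-1}\log^d(e^d+\nu)$ if $d\le4$, and $R_\nu(f)\lesssim\nu^{-4/d}$ if $d\ge5$.
\end{lemma}

\begin{proof}
We may assume that $\nu\ge1$. Here $M(x,t)$ does not depend on $t$, so $\tau=r(\nu u)$. It suffices to show that $W(\epsilon)\lesssim\epsilon L^d$, where $L:=\log(e/\epsilon)$. Indeed, $R_\nu(f)=W(1/\nu)$ for $d\le4$, while for $d\ge5$ the bound $P(u\le\epsilon)\le W(\epsilon)$ gives $\int u^{-4/d}dP\lesssim1$.

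Take the standard simplex, with barycentric coordinates $\lambda_0,\ldots,\lambda_d$. Label the vertices so that $f\propto\exp(-\sum_ib_i\lambda_i)$ with $b_i\ge b_0=0$, and put $y_i:=(1+b_i)\lambda_i$. The range of $(y_1,\ldots,y_d)$ contains the standard simplex, so this vector has density $\lesssim\exp(-\sum_{i\ge1}y_i)$. Since $f$ is non-increasing along rays from vertex $0$, we also have $P(\lambda_0\ge\epsilon)\ge(1-\epsilon)^d$. So $\Omega:=\{\epsilon\le y_i\le L\text{ for }0\le i\le d\}$ satisfies $P(\Omega^c)\lesssim\epsilon$.

On the part of $\Omega$ where $\lambda_k$ is the largest coordinate, we have $b_k\le(d+1)L$. Use $(\lambda_i)_{i\ne k}$ as coordinates there. Then $M(x,1)$ contains the box with half-sides $d^{-1}(\lambda_i^{-1}+b_i+b_k)^{-1}$, so
\[
|M(x,1)|^{-1}\lesssim\prod_{i\ne k}(\lambda_i^{-1}+b_i+b_k).
\]
Each factor has integral $\lesssim L$ over $\{\lambda_i\in[0,1]:\epsilon\le y_i\le L\}$. Hence
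\[
W(\epsilon)\le P(\Omega^c)+\epsilon\int_\Omega|M(x,1)|^{-1}dx\lesssim\epsilon L^d.\qedhere
\]
\end{proof}

\subsection{A crude bound on the likelihood ratio}

\begin{lemma}\label{ustat}
There is $C=C(d)$ such that $\E\{\dx(\hat f_n,f)-C-K\}_+\lesssim1/(nK)$ for all $K>0$, $n\ge d+1$ and $f\in\F_d$.
\end{lemma}

\begin{proof}
Let $g\in\F_d$, and let $x_0,\ldots,x_d$ span a simplex of volume $V>0$. By concavity and Jensen's inequality, the integral of $g$ over this simplex is at least $V\exp\{(d+1)^{-1}\sum_i\log g(x_i)\}$, and it is at most $1$. Apply this to $\hat f_n$ and average over all $(d+1)$-subsets of the data. We find that $\dx(\hat f_n,f)\le U_n$, where $U_n$ is the $U$-statistic with kernel
\[
-\log V-\frac1{d+1}\sum_{i=0}^d\phi(x_i).
\]

The kernel is affine invariant, so take $f$ isotropic. Then $\int\phi^2f\lesssim1$ by \eqref{iso}. The quantity $d!\,V$ is the product of the distances from each point to the affine hull of its predecessors. The logarithm of each distance has bounded second moment, because $f$ has exponential tails and its one-dimensional marginals have bounded densities. So the kernel has second moment $O(1)$. Hence $\E U_n\le C$ and $\mathrm{Var}(U_n)\lesssim1/n$. Finally, use $(y-K)_+\le y^2/K$.
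\end{proof}

\begin{thebibliography}{99}

\bibitem[Abdelkader and Mount(2018)]{AM2018}
Abdelkader, A. and Mount, D. M. (2018). Economical Delone sets for approximating convex bodies. \emph{Proc. 16th Scandinavian Symposium and Workshops on Algorithm Theory}.

\bibitem[B\'ar\'any and Larman(1988)]{BL1988}
B\'ar\'any, I. and Larman, D. G. (1988). Convex bodies, economic cap coverings, random polytopes. \emph{Mathematika}, 35, 274--291.

\bibitem[Birg\'e(1983)]{Birge1983}
Birg\'e, L. (1983). Approximation dans les espaces m\'etriques et th\'eorie de l'estimation. \emph{Z. Wahrsch. Verw. Gebiete}, 65, 181--237.

\bibitem[Bobkov(1996)]{Bobkov1996}
Bobkov, S. (1996). Extremal properties of half-spaces for log-concave distributions. \emph{Ann. Probab.}, 24, 35--48.

\bibitem[Bronshtein(1976)]{Bronshtein1976}
Bronshtein, E. M. (1976). $\epsilon$-entropy of convex sets and functions. \emph{Siberian Math. J.}, 17, 393--398.

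\bibitem[Cai and Low(2015)]{CL2015}
Cai, T. T. and Low, M. G. (2015). A framework for estimation of convex functions. \emph{Statist. Sinica}, 25, 423--456.

\bibitem[Chatterjee(2014)]{Chatterjee2014}
Chatterjee, S. (2014). A new perspective on least squares under convex constraint. \emph{Ann. Statist.}, 42, 2340--2381.

\bibitem[Cule et~al.(2010)]{CSS2010}
Cule, M., Samworth, R. and Stewart, M. (2010). Maximum likelihood estimation of a multi-dimensional log-concave density. \emph{J. Roy. Statist. Soc. B}, 72, 545--607.

\bibitem[D\"umbgen et~al.(2011)]{DSS2011}
D\"umbgen, L., Samworth, R. and Schuhmacher, D. (2011). Approximation by log-concave distributions, with applications to regression. \emph{Ann. Statist.}, 39, 702--730.

\bibitem[Feng et~al.(2021)]{FGKS2021}
Feng, O. Y., Guntuboyina, A., Kim, A. K. H. and Samworth, R. J. (2021). Adaptation in multivariate log-concave density estimation. \emph{Ann. Statist.}, 49, 129--153.

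\bibitem[Kim et~al.(2018)]{KGS2018}
Kim, A. K. H., Guntuboyina, A. and Samworth, R. J. (2018). Adaptation in log-concave density estimation. \emph{Ann. Statist.}, 46, 2279--2306.

\bibitem[Kim and Samworth(2016)]{KS2016}
Kim, A. K. H. and Samworth, R. J. (2016). Global rates of convergence in log-concave density estimation. \emph{Ann. Statist.}, 44, 2756--2779.

\bibitem[Kur et~al.(2019)]{KDR2019}
Kur, G., Dagan, Y. and Rakhlin, A. (2019). Optimality of maximum likelihood for log-concave density estimation and bounded convex regression. arXiv:1903.05315.

\bibitem[Kur et~al.(2024)]{KGGS2024}
Kur, G., Gao, F., Guntuboyina, A. and Sen, B. (2024). Convex regression in multidimensions: suboptimality of least squares estimators. \emph{Ann. Statist.}, 52. arXiv:2006.02044.

\bibitem[Kur and Guntuboyina(2025)]{KG2025}
Kur, G. and Guntuboyina, A. (2025). Adaptive convergence rates for log-concave maximum likelihood. \emph{Proc. 28th AISTATS}, PMLR 258, 1450--1458.

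\bibitem[Macbeath(1952)]{Macbeath1952}
Macbeath, A. M. (1952). A theorem on non-homogeneous lattices. \emph{Ann. of Math.}, 56, 269--293.

\bibitem[Pafis(2026)]{Pafis2026}
Pafis, M. (2026). Economic cap coverings for log-concave measures. arXiv:2611.29013.

\bibitem[Samworth(2025)]{Samworth2025}
Samworth, R. J. (2025). Nonparametric inference under shape constraints: past, present and future. arXiv:2509.26040.

\bibitem[Seregin and Wellner(2010)]{SW2010}
Seregin, A. and Wellner, J. A. (2010). Nonparametric estimation of multivariate convex-transformed densities. \emph{Ann. Statist.}, 38, 3751--3781.

\bibitem[Tsybakov(2009)]{Tsybakov2009}
Tsybakov, A. B. (2009). \emph{Introduction to Nonparametric Estimation}. Springer, New York.

\end{thebibliography}

\end{document}
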